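\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\calS}{\mathcal{S}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\fa}{\mathfrak{a}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\GL}{GL}
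\DeclareMathOperator{\SL}{SL}

\title{Genus two curves with $p+1$ points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Elkies showed that an elliptic curve over $\Q$ has exactly $p+1$ points modulo infinitely many primes $p$. We prove the same for more than half of the genus two curves $y^2=f(x)$ with $f$ a monic integer quintic. The proof rests on a reciprocity law for the equations of Humbert surfaces, which shows under explicit local conditions that one such prime forces infinitely many. It also applies over number fields with no real place.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Frobenius trace zero}
Every elliptic curve over $\Q$ has trace of Frobenius equal to $0$ at infinitely many primes. This is Elkies' theorem on supersingular primes \cite{Elk87}. Here we reach the same conclusion for a majority of odd degree curves of genus two.

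For a monic separable quintic $f$, let $C_f$ be the smooth projective curve with equation $y^2=f(x)$, and let $J_f$ be its Jacobian.

\begin{theorem}\label{thm:density}
Order the monic quintics $f\in\Z[x]$ by the largest absolute value of their coefficients. The set of $f$ such that $\End (J_f)_{\overline{\Q}}=\Z$ and
\[
\#C_f(\F_p)=p+1\quad\text{for infinitely many primes }p
\]
has lower density at least
\begin{equation}\label{eqn:density}
\frac58\prod_{p>2}\Big(1-\frac{p+1}{2p^3}\Big)>0.54.
\end{equation}
\end{theorem}

When the Jacobian has no extra endomorphisms these primes have density $0$, so the Chebotarev density theorem cannot supply them. The heuristics of Lang and Trotter \cite{LT76}, carried over to higher dimension in \cite{Kat09,CDSS17}, suggest that about $\sqrt{X}/\log X$ of them lie below $X$. There are upper bounds in this direction \cite{CDSS17,CW22}. We are not aware of any published proof that there are infinitely many, for any abelian surface with geometric endomorphism ring $\Z$.

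\subsection{A criterion}\label{sec:criterion}
Theorem~\ref{thm:density} comes from a statement about individual curves. Let $K$ be a number field and $f\in\OO_K[x]$ a monic quintic of discriminant $\Delta\neq0$. For a prime $v\nmid 2\Delta$ of norm $q$, write the characteristic polynomial of Frobenius on $J_f$ as
\[
T^4-a_vT^3+b_vT^2-qa_vT+q^2 .
\]
Thus $\#C_f(\F_q)=q+1-a_v$. If $a_v=0$ then $\#C_f(\F_{q^2})=q^2+1+2b_v$.

\begin{definition}
A prime $v\nmid2\Delta$ is \emph{quartic} if $f\bmod v$ has an irreducible factor of degree $4$. It is \emph{special} if it is quartic and $a_v=0$. We call $f$ \emph{admissible} if, for every $v\mid 2\Delta$, the Galois group of $f$ over $K_v$ contains no $4$-cycle.
\end{definition}

\begin{theorem}\label{thm:Q}
Let $f\in\Z[x]$ be an admissible quintic with $\End (J_f)_{\overline\Q}=\Z$. Assume that $f$ has a special prime $p$ such that $-b_p$ is not a non-zero square modulo $p$. Then $f$ has infinitely many special primes.
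\end{theorem}

The hypotheses can often be checked by hand. By a theorem of Zarhin \cite{Zar00}, the condition on endomorphisms holds whenever $f$ has Galois group $S_5$.

\begin{example}\label{ex:intro}
The curve
\[
y^2=x^5-3x+5
\]
has $p+1$ points over $\F_p$ for infinitely many $p$. Here one applies Theorem~\ref{thm:Q} with the special prime $5$ (see \S\ref{sec:examples}).
\end{example}

A Jacobian of trace zero has many geometric endomorphisms, which gives the following.

\begin{corollary}\label{cor:square}
Let $f\in\Z[x]$ have infinitely many special primes. Then $J_f\bmod p$ is geometrically isogenous to the square of an elliptic curve for infinitely many $p$. At these primes the Kummer surface of $J_f$ has geometric Picard number at least $20$.
\end{corollary}

This applies to the quintics of Theorem~\ref{thm:Q} and to those produced in the proof of Theorem~\ref{thm:density}. Their Kummer surfaces have Picard number $17$ over $\overline\Q$.

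\subsection{Proof ingredients}
We use Hilbert reciprocity and the deformation theory of endomorphisms.

The general plan is that of Elkies \cite{Elk87}: evaluate the equation of a special divisor at the given point, and use reciprocity to find a new inert prime dividing the value. His divisors are sets of CM points, whose endomorphisms are defined over a fixed imaginary quadratic extension. Ours are the Humbert surfaces \cite{Hum99}, which parametrise abelian surfaces with real multiplication of discriminant $D$. For these no fixed quadratic field is available.

For $D\equiv5\bmod 8$, however, real multiplication makes the $2$-torsion into a vector space over $\F_4$, and only even permutations of the roots of $f$ can act $\F_4$-linearly. (This is familiar when $D=5$; see \cite{Wil00}.) We may therefore work with the field $K(\sqrt\Delta)$. We construct a polynomial $\Psi_D$ cutting out the Humbert surface and consider the Hilbert symbols $(\Delta,\Psi_D(f))_v$. Group theory shows that they are trivial unless the local Galois group contains a $4$-cycle. At a quartic prime the symbol counts vectors of norm $D$ in a lattice of endomorphisms, weighted by how far they lift. This way of computing local intersections goes back to Gross--Keating \cite{GK93} and Kudla--Rapoport \cite{KR00}. In our case the lattice has rank $2$ at special primes and is zero otherwise.

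Elkies obtains his contradiction from a sign at the real place. For us the real places contribute nothing, and the contradiction comes from the given special prime instead. There the weights have a logarithmic singularity along a $p$-adic line. By approaching this line we change the parity of one contribution while keeping the others fixed.

Elkies' theorem has been extended to many other one-parameter families \cite{Sad04,Jao05,BG08,LMPT25}, and recently to Shimura curves of any genus \cite{Shi26}. The Jacobians considered here lie on no proper special subvariety of the Siegel threefold. For such surfaces, Shankar--Shankar--Tang--Tayou \cite{SSTT22} and Tayou \cite{Tay25}, building on Charles \cite{Cha18}, produce infinitely many primes of geometrically non-simple reduction. Their results need no local hypotheses. They do not determine the trace of Frobenius, and they do not show that the two elliptic factors are isogenous, as Corollary~\ref{cor:square} does.

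\subsection{Limits of the method}
We prove infinitude only, and we do not reach every curve. Admissibility is needed because we cannot evaluate the Hilbert symbol at a bad prime whose Galois group contains a $4$-cycle. The rational Weierstrass point is needed to bound the rank of our lattices: for a sextic, a prime with Frobenius polynomial $(T^2-p)^2$ can contribute a lattice of rank $4$. The following therefore remains open.

\begin{question}
Does every curve of genus two over $\Q$ have exactly $p+1$ points modulo infinitely many primes $p$?
\end{question}

\subsection{Generalisation to number fields}
Elkies' theorem holds over any number field with a real place \cite{Elk89}. Our most general explicit criterion makes no assumption on the archimedean places. Taking $K=\Q$ recovers Theorem~\ref{thm:Q}.

\begin{theorem}\label{thm:K}
Let $K$ be a number field and $f\in\OO_K[x]$ an admissible quintic with $\End(J_f)_{\overline K}=\Z$. Assume that $f$ has a special prime $\pp$, of residue characteristic $p$, such that
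\begin{enumerate}
\item $K_\pp=\Q_p$;
\item $-b_\pp$ is not a non-zero square modulo $p$;
\item no other prime above $p$ is special.
\end{enumerate}
Then $f$ has infinitely many special primes.
\end{theorem}

\subsection*{Outline of the paper}
The group theory is in \S\ref{sec:two}. In \S\ref{sec:local} we describe the endomorphisms at a quartic prime and their lifts. In \S\ref{sec:Humbert} we construct $\Psi_D$ and prove the reciprocity law (Proposition~\ref{prop:reciprocity}), from which we deduce Theorem~\ref{thm:K} in \S\ref{sec:main}. Examples and the proof of Corollary~\ref{cor:square} are in \S\ref{sec:examples}. In \S\ref{sec:100} we show that $100\%$ of quintics have a suitable special prime, and prove Theorem~\ref{thm:density}.

\subsection{Notation and conventions}\label{sec:notation}
Consider a free module of rank $4$ with a perfect alternating form $\langle\cdot,\cdot\rangle$. We call an endomorphism $\theta$ \emph{alternating} if $\langle\theta u,u\rangle=0$ for all $u$. Such a $\theta$ is annihilated by a monic quadratic $P_\theta(T)$, namely the normalised Pfaffian of $\langle(T-\theta)\cdot,\cdot\rangle$, and $P_\theta^2$ is its characteristic polynomial.

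Jacobians carry their principal polarisations, and $\dagger$ denotes the Rosati involution. An endomorphism $\omega$ is \emph{symmetric} if $\omega^\dagger=\omega$. In characteristic different from $2$, a symmetric $\omega$ is alternating on the $2$-adic Tate module, hence on the $2$-torsion. The polynomial $P_\omega$ then lies in $\Z[T]$.

\section{Two-torsion}\label{sec:two}

Let $M$ be the $\F_2$-vector space with generators $P_1,\dots,P_5$ and the single relation $\sum P_i=0$. Give it the alternating form with $\langle P_i,P_j\rangle=1$ for $i\ne j$, and the permutation action of $S_5$. An ordering $e_1,\dots,e_5$ of the roots of $f$ identifies $M$ with $J_f[2]$ and its Weil pairing, via $P_i\mapsto(e_i,0)-\infty$. Let
\[
\Omega=\{\theta\in\End M:\theta\text{ is alternating and }\theta^2+\theta+1=0\}.
\]
An alternating $\theta$ lies in $\Omega$ if and only if $P_\theta$ has no root in $\F_2$, that is, if and only if $\theta$ and $\theta+1$ are both invertible. Let $\Pi$ be the set of pairs $\{\theta,\theta+1\}$ with $\theta\in\Omega$. The group $S_5$ acts on $\Omega$ and $\Pi$ by conjugation.

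\begin{lemma}\label{lem:graphs}
We have $\#\Pi=6$. If $g\in S_5$ is a $4$-cycle, then exactly eight alternating $\theta$ satisfy $g\theta g^{-1}+\theta\in\{0,1\}$. Four of them satisfy $g\theta g^{-1}=\theta+1$, and these four lie in $\Omega$.
\end{lemma}

\begin{proof}
Use the basis $P_1,\dots,P_4$. To an alternating $\theta$ attach the graph on $\{1,2,3,4\}$ whose edges are the $ij$ with $\langle\theta P_i,P_j\rangle=1$. This gives a bijection with the set of all such graphs, and $\theta+1$ corresponds to the complementary graph. By the formula for the Pfaffian, $\theta$ is invertible exactly when its graph contains an odd number of the three perfect matchings. So $\theta\in\Omega$ if and only if one matching lies in the graph, one lies in the complement, and one is split between them. Hence $\#\Omega=3!\cdot2=12$.

We may take $g=(1234)$. It has two orbits on edges, the four sides and the two diagonals, so it fixes four graphs. It sends a graph to its complement exactly when the graph consists of two opposite sides and one diagonal. There are four of these, and they lie in $\Omega$ by the description above.
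\end{proof}

\begin{lemma}\label{lem:odd}
Let $\theta\in\Omega$, and let $g\in S_5$ be an odd permutation which fixes the pair $\{\theta,\theta+1\}$. Then $g$ is a $4$-cycle and $g\theta g^{-1}=\theta+1$. Moreover $S_5$ acts transitively on $\Pi$, and the only non-trivial homomorphism from a stabiliser to $\{\pm1\}$ is the sign.
\end{lemma}

\begin{proof}
The element $\theta$ makes $M$ into a plane over $\F_4$, on which the stabiliser $G$ of the pair acts semilinearly. A transposition fixes a subspace of $M$ of dimension $3$ over $\F_2$. But the fixed space of an $\F_4$-linear map has even dimension, and that of a conjugate-linear involution has dimension $2$ by Galois descent. So $G$ contains no transposition. It then contains no element of order $6$ either, as the cube of such an element is a transposition. Thus $g$ is a $4$-cycle. Since $\GL_2(\F_4)$ has no element of order $4$, it does not commute with $\theta$.

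By Lemma~\ref{lem:graphs}, some stabiliser contains a $4$-cycle and has order at least $20$. The subgroups of $S_5$ of order at least $20$ are, up to conjugacy, $S_5$, $A_5$, $S_4$ and $\F_5\rtimes\F_5^\times$. Only the last contains a $4$-cycle and no transposition. It has index $6$ and cyclic abelianisation, which gives the remaining claims.
\end{proof}

\section{Endomorphisms modulo a prime}\label{sec:local}

In this section $K_v$ is a finite extension of $\Q_p$ with $p$ odd, with ring of integers $\OO_v$ and residue field $\F_q$. We fix a monic quintic $f\in\OO_v[x]$ with unit discriminant, and write $J$ for its Jacobian over $\OO_v$. The words \emph{quartic} and \emph{special} keep their meaning from \S\ref{sec:criterion}.

\subsection{The lattice at a quartic prime}
Let $R_v=\End J_{\overline\F_q}$ and let $\pi\in R_v$ be the Frobenius endomorphism, so that $\pi\pi^\dagger=q$. The Frobenius automorphism $\sigma$ of $\overline\F_q$ acts on $R_v$ by $\sigma\xi=\pi\xi\pi^{-1}$, and this action has finite order. Put
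\begin{gather*}
L_v=\{\xi\in R_v:\xi^\dagger=\xi,\ \sigma\xi=-\xi\},\qquad V_v=L_v\otimes\Q,\\
X_v=\{\xi\in L_v:\xi\equiv1\bmod 2R_v\}.
\end{gather*}
Each $\xi\in L_v$ is conjugate to $-\xi$, so it has trace zero. Hence $Q(\xi):=\xi^2$ is an integer, by \S\ref{sec:notation}. The quadratic form $Q$ is positive definite because the Rosati involution is positive. The set $X_v$ is a union of cosets of $2L_v$.

\begin{lemma}\label{lem:quartic}
Let $v$ be quartic. Then the order of $\sigma$ on $R_v$ is a power of $2$. If $v$ is not special then $L_v=0$.
\end{lemma}

\begin{proof}
On $J[2]$ the endomorphism $\pi$ acts as a $4$-cycle, so $\pi^{2^j}\to1$ on the $2$-adic Tate module. As $\sigma$ has finite order, $\sigma^{2^j}=1$ for large $j$. A non-zero $\xi\in L_v$ is invertible in $R_v\otimes\Q$ and conjugates $\pi$ to $-\pi$, which forces $a_v=0$.
\end{proof}

\begin{lemma}\label{lem:special}
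Let $v$ be special, and put $\eta=\pi-\pi^\dagger$ and $E_v=\Q[\eta]$.
\begin{enumerate}
\item The integer $b_v$ is even and $|b_v|<2q$.
\item We have $\eta^2=-2q-b_v$, so $E_v$ is an imaginary quadratic field. The space $V_v$ has dimension one over $E_v$, and $Q(\gamma\xi)=\gamma\bar\gamma\,Q(\xi)$ for $\gamma\in E_v$.
\item There is $\xi\in X_v$ with $Q(\xi)\equiv5\bmod8$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The polynomial $T^4+b_vT^2+q^2$ is congruent to $(T+1)^4$ modulo $2$, so $b_v$ is even. The Weil bound gives $|b_v|\le2q$. As $\pi$ is semisimple, equality would give $\pi^2=\pm q$. This is impossible, since $\pi^2$ acts non-trivially on $J[2]$.

(2) Let $\pm\alpha,\pm\bar\alpha$ be the eigenvalues of $\pi$. Conjugation by $\pi$ acts on the alternating endomorphisms of the rational $2$-adic Tate module. Its eigenvalues are the pairwise products of those of $\pi$ divided by $q$, namely
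\[
1,\ 1,\ -1,\ -1,\ -\alpha^2/q,\ -\bar\alpha^2/q .
\]
By (1) we have $\alpha^2\ne q$, so the $(-1)$-eigenspace has dimension $2$. Its elements commute with $\pi^2$. Tate's theorem \cite{Tat66} over $\F_{q^2}$ therefore shows that it equals $L_v\otimes\Q_2$. So $\dim_\Q V_v=2$.

We have $\eta^2=\pi^2+q^2\pi^{-2}-2q=-b_v-2q$. Also $\eta^\dagger=-\eta$, and $\eta$ commutes with $\pi$ and anticommutes with every $\xi\in V_v$. It follows that $\eta V_v\subset V_v$ and that $\xi\gamma=\bar\gamma\xi$ for $\gamma\in E_v$. This proves (2).

(3) Let $\Lambda=\{\omega\in R_v:\omega^\dagger=\omega,\ \sigma\omega+\omega\in\Z\}$. This is a saturated sublattice of $R_v$ with $\Lambda\otimes\Q=\Q\oplus V_v$. So $\Lambda/2\Lambda$ has order $8$ and embeds in $\End J[2]$. Its image consists of alternating $\theta$ with $\pi\theta\pi^{-1}+\theta\in\{0,1\}$, and by Lemma~\ref{lem:graphs} it must contain all of them. Hence some $\omega\in\Lambda$ reduces to an element of $\Omega$. Then $P_\omega=T^2-tT+n$ with $t$ and $n$ odd, and taking traces gives $\sigma\omega+\omega=t$. Now $\xi=2\omega-t$ lies in $X_v$, and $Q(\xi)=t^2-4n\equiv5\bmod8$.
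\end{proof}

\subsection{Lifting}\label{sec:lifting}
Let $\breve\OO$ be the completed maximal unramified extension of $\OO_v$, with maximal ideal $\mm$. For $\xi\in R_v$ define
\[
\mu_v(\xi)=\sup\{n\geq1:\xi\text{ lifts to an endomorphism of }J\text{ over }\breve\OO/\mm^n\}.
\]
Lifts are unique when they exist, and $R_{v,n}=\{\xi:\mu_v(\xi)\ge n\}$ is a subring of $R_v$. It is stable under $\sigma$, because $J$ is defined over $\OO_v$. By Drinfeld's rigidity lemma \cite[Lem.~1.1.3]{Kat81}, it contains $p^aR_v$ for some $a$ depending on $n$. In particular
\begin{equation}\label{eqn:prime-to-p}
\mu_v(c\xi+d)=\mu_v(\xi)\qquad(c,d\in\Z,\ p\nmid c).
\end{equation}

\begin{lemma}\label{lem:continuity}
Assume that $\End J_{\overline K_v}=\Z$. Then $\mu_v$ is finite on $R_v\setminus\Z$. If a sequence $\xi_j\in L_v$ converges in $V_v\otimes\Q_p$ to a non-zero element of $V_v$, then $\mu_v(\xi_j)$ is eventually constant.
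\end{lemma}

\begin{proof}
If $\mu_v(\xi)=\infty$ then $\xi$ lifts to $\breve\OO$ by Grothendieck's existence theorem, so $\xi\in\Z$. For the second claim, the limit $\xi$ lies in $V_v\cap(L_v\otimes\Z_p)$. After multiplying the sequence by an integer prime to $p$, we may assume that $\xi\in L_v$. Let $n=\mu_v(\xi)<\infty$. For large $j$ we have $\xi_j-\xi\in R_{v,n+1}$, whence $\mu_v(\xi_j)=n$.
\end{proof}

For finer information we use the theorems of Serre--Tate and Grothendieck--Messing \cite[Ch.~V]{Mes72}, in the following form. Let $B$ be an Artin local ring of residue characteristic $p$, let $I$ be an ideal with nilpotent divided powers, and let $A$ be a principally polarised abelian surface over $B$. An endomorphism $\xi$ of $A$ over $B/I$ acts on $H^1_{\mathrm{dR}}(A/B)$, and it lifts to $B$ if and only if it preserves the Hodge filtration.

The Hodge filtration is a Lagrangian plane for the pairing given by the polarisation. Let $u_1,u_2$ be a basis of it. If $\xi$ is symmetric then it is self-adjoint for this pairing, hence alternating as $p$ is odd. So for symmetric $\xi$ we have
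\begin{equation}\label{eqn:GM}
\xi\text{ lifts to }B\iff\langle\xi u_1,u_2\rangle=0 .
\end{equation}

\begin{lemma}\label{lem:linear}
Assume that $K_v=\Q_p$. There is a linear form $\lambda:V_v\otimes\Q_p\to\Q_p$ such that $\mu_v(\xi)=\ord_p\lambda(\xi)$ for all $\xi\in L_v$.
\end{lemma}

\begin{proof}
Here $\breve\OO=W(\overline\F_p)$, and $R_v$ acts on $H^1_{\mathrm{dR}}(J/\Z_p)\otimes\breve\OO$ through crystalline cohomology. Choose a basis $u_1,u_2$ of the Hodge filtration over $\Z_p$ and put $\lambda_0(\xi)=\langle\xi u_1,u_2\rangle$. As $p>2$, the ideal $(p)$ of $\breve\OO/p^n$ has nilpotent divided powers. So \eqref{eqn:GM} gives $\mu_v(\xi)=\ord_p\lambda_0(\xi)$. For $\xi\in L_v$ we have $\sigma\lambda_0(\xi)=\lambda_0(\sigma\xi)=-\lambda_0(\xi)$. We may therefore take $\lambda=\lambda_0/w$, where $w\in\breve\OO^\times$ satisfies $\sigma w=-w$.
\end{proof}

\begin{definition}
A special prime $v$ is \emph{anisotropic} if $K_v=\Q_p$ and the kernel of $\lambda$ contains no non-zero vector on which $Q$ vanishes.
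\end{definition}

\begin{lemma}\label{lem:anisotropic}
Let $v$ be special with $K_v=\Q_p$. If $-b_v$ is not a non-zero square modulo $p$, then $v$ is anisotropic.
\end{lemma}

\begin{proof}
If $p\nmid b_v$ then $p$ is inert in $E_v=\Q(\sqrt{-2p-b_v})$. If $p\mid b_v$ then $b_v=0$ by Lemma~\ref{lem:special}(1), and $p$ ramifies. In both cases $E_v\otimes\Q_p$ is a field, so $Q$ has no non-trivial zero on $V_v\otimes\Q_p$.
\end{proof}

\section{Humbert polynomials}\label{sec:Humbert}

Throughout this section $D\equiv5\bmod8$ is a positive integer. In particular $D$ is not a square.

\subsection{Construction}
A \emph{$D$-endomorphism} is a symmetric endomorphism $\omega$ with
\[
\omega^2-\omega=(D-1)/4,\qquad\text{equivalently}\qquad(2\omega-1)^2=D .
\]
If $\omega$ is a $D$-endomorphism then so is $1-\omega$. Since $(D-1)/4$ is odd, $\omega$ acts on the $2$-torsion by an element of $\Omega$.

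Let $e_1,\dots,e_5$ be variables, $\delta=\prod_{i<j}(e_i-e_j)$, and
\[
U=\Spec\Z[e_1,\dots,e_5,1/2\delta].
\]
Let $\mathcal J\to U$ be the Jacobian of $y^2=\prod(x-e_i)$, so that $\mathcal J[2]$ is the constant group $M$. For $\theta\in\Omega$, let $Z_\theta\to U$ be the scheme of $D$-endomorphisms of $\mathcal J$ which act on $M$ as $\theta$. This morphism is finite and unramified. Indeed, the endomorphism scheme of $\mathcal J$ is unramified and satisfies the valuative criterion of properness, and fixing the characteristic polynomial of $\omega^\dagger\omega$ gives a subscheme of finite type. Let $\mathcal I_\theta$ be the zeroth Fitting ideal of the $\OO_U$-module $\OO_{Z_\theta}$.

The local part of the next lemma is a standard property of special divisors (cf.~\cite{KR00}).

\begin{lemma}\label{lem:principal}
The ideal $\mathcal I_\theta$ is principal and non-zero.
\end{lemma}

\begin{proof}
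The generic quintic has Galois group $S_5$, so by \cite{Zar00} its Jacobian has no $D$-endomorphism. Hence $\mathcal I_\theta\neq0$. The coordinate ring of $U$ is a unique factorisation domain, so it suffices to show that $\mathcal I_\theta$ is locally principal. We may check this over the completed strict henselisation $(B,\mathfrak n)$ at a closed point. As $Z_\theta$ is finite and unramified, we have
\[
Z_\theta\times_U\Spec B=\coprod_\omega\Spec B/I_\omega,\qquad \mathcal I_\theta B=\prod_\omega I_\omega,
\]
where $\omega$ runs over the points of the closed fibre.

Fix $\omega$ and put $B'=B/(\mathfrak nI_\omega+\mathfrak n^k)$. For large $k$, the Artin--Rees lemma identifies the image $I'$ of $I_\omega$ in $B'$ with $I_\omega/\mathfrak nI_\omega$. The ideal $I'$ has square zero, and we give it the trivial divided powers. Let $h=\langle\omega u_1,u_2\rangle\in I'$. By \eqref{eqn:GM}, $\omega$ lifts to $B'/(h)$, so $I'=(h)$. Nakayama's lemma now shows that $I_\omega$ is principal.
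\end{proof}

The map $\omega\mapsto1-\omega$ identifies $Z_\theta$ with $Z_{\theta+1}$. So $\mathcal I_\theta$ depends only on the pair $s=\{\theta,\theta+1\}$, and we write it as $\mathcal I_s$. Let $S_5$ act on $\Z[e_1,\dots,e_5]$ by $ge_i=e_{g(i)}$. Relabelling the roots does not change the curve, so $g\mathcal I_s=\mathcal I_{gs}$.

\begin{lemma}\label{lem:equivariant}
There are generators $\psi_s\in\Z[e_1,\dots,e_5]$ of the ideals $\mathcal I_s$ such that $g\psi_s=\psi_{gs}$ for all $g\in S_5$ and $s\in\Pi$.
\end{lemma}

\begin{proof}
Fix $s$. Up to sign, $\mathcal I_s$ has a unique generator in $\Z[e_1,\dots,e_5]$ which is divisible neither by $2$ nor by any $e_i-e_j$. The stabiliser of $s$ acts on it through a character with values in $\{\pm1\}$. By Lemma~\ref{lem:odd} this character is trivial or is the sign. After multiplying by $\delta$ in the second case, we obtain a generator $\psi_s$ fixed by the stabiliser. Now put $\psi_{gs}=g\psi_s$.
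\end{proof}

We define $\Psi_D=\prod_{s\in\Pi}\psi_s$. This is symmetric in the $e_i$, so it is an integer polynomial in the coefficients of the quintic.

\subsection{Valuations}
For the rest of this section $K$ is a number field, and $f\in\OO_K[x]$ is a monic quintic with $\End(J_f)_{\overline K}=\Z$. For a quartic prime $v$ put
\begin{equation}\label{eqn:Iv}
I_v(D)=\sum_{\substack{\xi\in X_v/\pm1\\ Q(\xi)=D}}\mu_v(\xi).
\end{equation}
By Lemma~\ref{lem:quartic}, this vanishes unless $v$ is special.

\begin{lemma}\label{lem:valuation}
We have $\Psi_D(f)\ne0$. For every quartic prime $v$, the difference $\ord_v\Psi_D(f)-I_v(D)$ is non-negative and even.
\end{lemma}

\begin{proof}
Let $v\nmid2\Delta$. An ordering of the roots of $f$ gives a point of $U(\breve\OO)$. The pullback of $Z_\theta$ to this point is $\coprod_\omega\Spec\breve\OO/\mm^{\mu_v(\omega)}$, where $\omega$ runs over the $D$-endomorphisms in $R_v$ inducing $\theta$. Fitting ideals commute with base change. Taking one $\theta$ from each pair, we find that
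\begin{equation}\label{eqn:intersection}
\ord_v\Psi_D(f)=\sum_{\{\omega,1-\omega\}}\mu_v(\omega),
\end{equation}
the sum being over all such pairs of $D$-endomorphisms in $R_v$. It is finite by Lemma~\ref{lem:continuity}, so $\Psi_D(f)\neq0$.

Now let $v$ be quartic. Then $\sigma$ permutes the pairs and preserves $\mu_v$. By Lemma~\ref{lem:quartic}, every non-trivial orbit has even size, so these orbits contribute an even number to \eqref{eqn:intersection}. On a fixed pair we have $\sigma\omega=\omega$ or $\sigma\omega=1-\omega$. The first case does not occur, since by Lemma~\ref{lem:odd} a $4$-cycle commutes with no element of $\Omega$. Thus $\omega\mapsto2\omega-1$ identifies the fixed pairs with the index set of \eqref{eqn:Iv}. It preserves $\mu_v$ by \eqref{eqn:prime-to-p}.
\end{proof}

\subsection{Reciprocity law}

\begin{proposition}\label{prop:reciprocity}
If $f$ is admissible, then $I_v(D)=0$ for all but finitely many special primes $v$, and
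\[
\sum_{v\text{ special}}I_v(D)\equiv0\bmod2 .
\]
\end{proposition}

\begin{proof}
The first claim follows from Lemma~\ref{lem:valuation}. For the second we compute the Hilbert symbol $(\Delta,\Psi_D(f))_v$ at each place $v$ of $K$. Let $e=(e_1,\dots,e_5)$ be the roots of $f$ in $\overline K_v$, and let $G_v\subset S_5$ be the Galois group of $f$ over $K_v$.

Suppose that $v$ is not a quartic prime. Then $G_v$ contains no $4$-cycle. For archimedean $v$ this holds because $\#G_v\le2$, and for $v\mid2\Delta$ it holds by admissibility. For the remaining $v$, the group $G_v$ is generated by a permutation which is not a $4$-cycle, so its order is not divisible by $4$.

By Lemma~\ref{lem:odd}, the stabiliser in $G_v$ of any $s\in\Pi$ therefore consists of even permutations. Its fixed field $F_s$ thus contains $\sqrt\Delta$. By Lemma~\ref{lem:equivariant} we have $\psi_s(e)\in F_s$ and
\[
\Psi_D(f)=\prod_{s\in G_v\backslash\Pi}N_{F_s/K_v}\big(\psi_s(e)\big).
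\]
So $\Psi_D(f)$ is a norm from $K_v(\sqrt\Delta)$, and the symbol is $1$.

Suppose that $v$ is quartic. Then $K_v(\sqrt\Delta)$ is the unramified quadratic extension. So the symbol is $(-1)^{\ord_v\Psi_D(f)}$, which equals $(-1)^{I_v(D)}$ by Lemma~\ref{lem:valuation}. The result now follows from Hilbert reciprocity.
\end{proof}

\section{Infinitely many special primes}\label{sec:main}

By Lemma~\ref{lem:anisotropic}, Theorem~\ref{thm:K} is a consequence of the following.

\begin{theorem}\label{thm:main}
Let $f\in\OO_K[x]$ be an admissible quintic with $\End(J_f)_{\overline K}=\Z$. Assume that $f$ has an anisotropic special prime $\pp$, and that no other special prime has the same residue characteristic $p$. Then $f$ has infinitely many special primes.
\end{theorem}

Assume for a contradiction that the set $\calS$ of special primes is finite. We will construct positive integers $D_j\equiv5\bmod8$ and a constant $c$ such that
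\begin{equation}\label{eqn:goal}
\sum_{v\in\calS}I_v(D_j)=j+c\qquad\text{for all large }j .
\end{equation}
This is incompatible with Proposition~\ref{prop:reciprocity}.

\subsection{Choice of a square class}
Write $E=E_\pp$. Let $\eta\in\OO_E$ and $\lambda$ be given by Lemmas~\ref{lem:special} and~\ref{lem:linear} at $\pp$. By Lemma~\ref{lem:continuity}, $\lambda$ vanishes at no non-zero element of $V_\pp$. Its kernel is therefore a line $\Q_p\kappa$, where we take $\kappa\in L_\pp\otimes\Z_p$, and
\begin{equation}\label{eqn:irrational}
\Q_p\kappa\cap V_\pp=0 .
\end{equation}
As $\pp$ is anisotropic, $Q(\kappa)\ne0$. So $\kappa$ generates $V_\pp\otimes\Q_p$ over $E\otimes\Q_p$, and in particular $\lambda(\eta\kappa)\neq0$.

Let $\calS'=\{v\in\calS:E_v\cong E\}$. For the $v\in\calS\setminus\calS'$, choose distinct primes $r_v\nmid 2p$ such that $r_v$ splits in $E$, is inert in $E_v$, and does not divide the discriminant of $L_v$ or of $L_\pp$. By Lemma~\ref{lem:special}(2), the non-zero values of $Q$ on $L_v$ have even $r_v$-adic valuation, while $L_\pp\otimes\Z_{r_v}$ is a hyperbolic plane.

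By Lemma~\ref{lem:special}(3) and the Chinese remainder theorem, there is $\xi_0\in X_\pp$ such that $D_0=Q(\xi_0)$ satisfies
\[
D_0\equiv5\bmod8,\qquad\ord_{r_v}D_0=1\quad(v\in\calS\setminus\calS'),
\]
and such that $\xi_0$ is as close to $\kappa$ in the $p$-adic topology as we wish. Elements of $E\otimes\Q_p$ close to $1$ are squares of units, so we may arrange that
\begin{equation}\label{eqn:gamma0}
\kappa=\gamma_0^2\xi_0\qquad\text{for some }\gamma_0\in(\OO_E\otimes\Z_p)^\times .
\end{equation}
Our choice of the $r_v$ ensures that
\begin{equation}\label{eqn:vanishing}
I_v(D_0\ell^2)=0\qquad\text{for all }v\in\calS\setminus\calS'\text{ and all odd }\ell .
\end{equation}

\subsection{Moving within the square class}
For $v\in\calS'$, fix an isomorphism $E_v\cong E$ and put
\[
\fa_v=\OO_EL_v\subset V_v,\qquad Y_v=\{\xi\in\fa_v:Q(\xi)=D_0\}.
\]
The set $Y_v$ is finite. For $\xi\in\fa_v$, let $m_v(\xi)=\mu_v(\xi)$ if $\xi\in X_v$, and $m_v(\xi)=0$ otherwise.

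\begin{lemma}\label{lem:three}
Let $\gamma\in\OO_E$ have norm a sufficiently large prime $\ell$. Then for $v\in\calS'$ we have
\begin{equation}\label{eqn:three}
I_v(D_0\ell^2)=\sum_{\xi\in Y_v/\pm1}\big(m_v(\gamma^2\xi)+m_v(\gamma\bar\gamma\xi)+m_v(\bar\gamma^2\xi)\big).
\end{equation}
\end{lemma}

\begin{proof}
Identify $V_v$ with $E$. Then $\fa_v$ is a fractional ideal and $Q$ is a fixed rational multiple of the norm. Let $\xi'\in\fa_v$ have $Q(\xi')=D_0\ell^2$. As $\ell$ is large, $(\gamma)\neq(\bar\gamma)$, and the norm of the integral ideal $\xi'\fa_v^{-1}$ is exactly divisible by $\ell^2$. So this ideal is divisible by precisely one of $\gamma^2$, $\gamma\bar\gamma$, $\bar\gamma^2$. Hence the set of such $\xi'$ is the disjoint union of $\gamma^2Y_v$, $\gamma\bar\gamma Y_v$ and $\bar\gamma^2Y_v$.
\end{proof}

Choose an even integer $N>0$ which is divisible by the residue characteristic of each $v\in\calS'$ and satisfies $N\fa_v\subset2L_v$ for these $v$. Whether an element of $\fa_v$ lies in $X_v$ then depends only on its class modulo $N\fa_v$.

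Every ray class of $E$ contains infinitely many prime ideals of degree one. So for each $j\geq 1$ there is $\gamma_j\in\OO_E$ of odd prime norm $\ell_j>j$ with
\begin{equation}\label{eqn:gammaj}
\begin{split}
\gamma_j&\equiv\gamma_0(1+p^j\eta)\bmod p^{2j},\\
\gamma_j&\equiv1\bmod r^j\qquad\text{for all primes }r\mid N,\ r\ne p .
\end{split}
\end{equation}
Put $D_j=D_0\ell_j^2$, so that $D_j\equiv 5\bmod 8$. By \eqref{eqn:vanishing} and \eqref{eqn:three}, for large $j$ the left-hand side of \eqref{eqn:goal} is a sum of a fixed finite collection of terms
\begin{equation}\label{eqn:terms}
m_v(\gamma_j^2\xi),\quad m_v(\gamma_j\bar\gamma_j\xi),\quad m_v(\bar\gamma_j^2\xi)\qquad(v\in\calS',\ \xi\in Y_v/\pm1).
\end{equation}

\begin{lemma}\label{lem:constant}
Every term in \eqref{eqn:terms} other than $m_\pp(\gamma_j^2\xi_0)$ is constant for large $j$.
\end{lemma}

\begin{proof}
The class of $\gamma_j$ modulo $N$ is eventually constant. So the vector in a given term either lies outside $X_v$ for all large $j$, and the term is $0$, or lies in $X_v$ for all large $j$. We assume the latter.

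If $v\neq\pp$, then its residue characteristic $r$ is different from $p$. By \eqref{eqn:gammaj} the vector converges $r$-adically to $\xi$, and Lemma~\ref{lem:continuity} applies.

If $v=\pp$, the vector converges $p$-adically to $\gamma_0^2\xi$, $\gamma_0\bar\gamma_0\xi$ or $\bar\gamma_0^2\xi$. By Lemma~\ref{lem:linear}, the term is eventually constant unless this limit lies in $\Q_p\kappa$. We take the three limits in turn.

If $\gamma_0^2\xi\in\Q_p\kappa$, then $\xi\in\Q_p\xi_0$ by \eqref{eqn:gamma0}. As $Q(\xi)=Q(\xi_0)$, we get $\xi=\pm\xi_0$. This is the excluded term.

The limit $\gamma_0\bar\gamma_0\xi$ is a non-zero scalar multiple of $\xi$, so it lies outside $\Q_p\kappa$ by \eqref{eqn:irrational}.

Finally suppose that $\bar\gamma_0^2\xi\in\Q_p\kappa$. Put $\beta=\gamma_0^2$ and write $\xi=u\xi_0$, where $u\in E$ has norm $1$. Then $\bar\beta u\in\Q_p\beta$, and comparing norms gives $\beta/\bar\beta=\pm u$. By Hilbert's Theorem 90 we have $\pm u=w/\bar w$ for some $w\in E^\times$. So $\beta/w$ is fixed by conjugation, and hence lies in $\Q_p^\times$. Thus $\kappa=\beta\xi_0$ is a scalar multiple of $w\xi_0\in V_\pp$, contrary to \eqref{eqn:irrational}.
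\end{proof}

\begin{lemma}\label{lem:growing}
For large $j$ we have $m_\pp(\gamma_j^2\xi_0)=j+\ord_p\lambda(\eta\kappa)$.
\end{lemma}

\begin{proof}
The vector $\gamma_j^2\xi_0$ lies in $\fa_\pp$, which agrees with $L_\pp$ away from $N$. It converges to $\kappa\in L_\pp\otimes\Z_p$ at $p$, and to $\xi_0$ at the other primes dividing $N$, including $2$. For large $j$ it therefore lies in $\xi_0+2L_\pp\subset X_\pp$. By \eqref{eqn:gamma0} and \eqref{eqn:gammaj} we have
\[
\gamma_j^2\xi_0\equiv\kappa+2p^j\eta\kappa\mod p^{2j}(\fa_\pp\otimes\Z_p).
\]
Since $\lambda(\kappa)=0$ and $\lambda(\eta\kappa)\ne0$, the claim follows from Lemma~\ref{lem:linear}.
\end{proof}

Lemmas~\ref{lem:constant} and~\ref{lem:growing} give \eqref{eqn:goal}. This proves Theorem~\ref{thm:main}, and with it Theorems~\ref{thm:Q} and~\ref{thm:K}. \qed

\section{Examples and applications}\label{sec:examples}

\subsection{Testing admissibility}

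\begin{lemma}\label{lem:admissible}
A monic separable quintic $f\in\OO_K[x]$ is admissible if the following hold.
\begin{enumerate}
\item For every prime $v$, the reduction $f\bmod v$ is divisible neither by the square of an irreducible quadratic nor by the fourth power of a linear polynomial.
\item For every $v\mid2$, the reduction $f\bmod v$ has no irreducible factor of degree $4$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that $v\mid2\Delta$ and that the Galois group of $f$ over $K_v$ contains a $4$-cycle. Then $f$ has a monic irreducible factor $h$ over $K_v$ of degree $4$ or $5$. By Hensel's lemma $h\bmod v$ is a power of an irreducible polynomial, so it is irreducible by (1). Hence $f\bmod v$ is separable. It follows that $v\mid 2$ and that the Galois group is generated by Frobenius, which must be a $4$-cycle. This contradicts (2).
\end{proof}

\subsection{Trinomials}
The next result contains Example~\ref{ex:intro}.

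\begin{proposition}
Let $a,b$ be coprime odd integers with $a\equiv\pm2\bmod5$ and $5\mid b$. Then $f=x^5+ax+b$ has infinitely many special primes.
\end{proposition}

\begin{proof}
We have
\[
f\equiv(x^2+x+1)(x^3+x^2+1)\bmod2,\qquad f\equiv x(x^4+a)\bmod5,
\]
and all the factors shown are irreducible. These factorisations imply that $f$ is irreducible over $\Q$ and that its Galois group contains a transposition. So the group is $S_5$, and $\End(J_f)_{\overline\Q}=\Z$ by \cite{Zar00}.

If $h^2$ divides $f$ modulo an odd prime, then $h$ divides $5f-xf'=4ax+5b$. This polynomial is non-zero modulo every odd prime, so $\deg h\le1$. Hence $f$ is admissible by Lemma~\ref{lem:admissible}.

The prime $5$ is quartic. The map $x\mapsto x^5+ax$ is additive on $\F_5$ and on $\F_{25}$, and it has trivial kernel on both, so it is a bijection. Therefore $\#C_f(\F_5)=6$ and $\#C_f(\F_{25})=26$. That is, $a_5=b_5=0$, and Theorem~\ref{thm:Q} applies.
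\end{proof}

\begin{example}
Let $K=\Q(i)$ and $f=x^5+(3-2i)x+(2+i)$. Its reductions modulo $1+i$, $2+i$ and $2-i$ are
\[
x^5+x+1,\qquad x^5+2x,\qquad x^5-x-1 .
\]
The argument above shows that $f$ is admissible with Galois group $S_5$, and that $\pp=(2+i)$ is special with $b_\pp=0$. The third reduction is irreducible, so $(2-i)$ is not special. By Theorem~\ref{thm:K}, we have $a_v=0$ for infinitely many primes $v$ of $\Q(i)$.
\end{example}

\subsection{Proof of Corollary~\ref{cor:square}}
Let $p$ be special. Over $\F_{p^2}$ the characteristic polynomial of Frobenius is $(T^2+b_pT+p^2)^2$. If $p\nmid b_p$, then the quadratic factor belongs to an ordinary elliptic curve, whose square is isogenous to $J_f\bmod p$ over $\F_{p^2}$ by \cite{Tat66}. Otherwise $b_p=0$ by Lemma~\ref{lem:special}(1). The reduction is then supersingular, so it is again geometrically isogenous to a square. The square of an elliptic curve over $\overline\F_p$ has Picard number at least $4$, and passing to the Kummer surface adds $16$. \qed

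\section{Applicability}\label{sec:100}

It remains to show that the special prime required by Theorem~\ref{thm:main} almost always exists. We order quintics as in Theorem~\ref{thm:density}.

\begin{theorem}\label{thm:100}
The monic quintics in $\Z[x]$ which have an anisotropic special prime have density $1$.
\end{theorem}

We first count modulo $p$, and then control the lifts to $\Z_p$.

\begin{lemma}\label{lem:count}
There is $c>0$ such that, for all large $p$, at least $cp^4$ monic separable quintics over $\F_p$ have an irreducible quartic factor and Frobenius trace zero.
\end{lemma}

\begin{proof}
Take $D=5$. By Lemma~\ref{lem:graphs} there are a $4$-cycle $g$ and $\theta\in\Omega$ with $g\theta g^{-1}=\theta+1$. We claim that $(Z_\theta)_\C$ is irreducible of dimension $4$.

Let $\OO=\Z[(1+\sqrt5)/2]$ and let $\mathbb H$ be the upper half-plane. Principally polarised complex abelian surfaces with a symmetric action of $\OO$ are parametrised by $\SL_2(\OO)\backslash\mathbb H^2$ \cite[Ch.~IX]{vdG88}. For such a surface, the symplectic identifications of the $2$-torsion with $M$ which carry $(1+\sqrt5)/2$ to $\theta$ form a torsor under $\SL_2(\F_4)$. Since $\SL_2(\OO)\to\SL_2(\F_4)$ is surjective, adding this level structure gives an irreducible surface. The Jacobians form a dense open subset of it. By Torelli's theorem $Z_\theta(\C)$ maps onto this subset, and the fibres are the orbits of the connected two-dimensional group of affine substitutions in $x$. This proves the claim.

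For large $p$ the fibre $(Z_\theta)_{\F_p}$ is therefore geometrically irreducible of dimension $4$. The formula
\[
\iota(e_1,\dots,e_5,\omega)=(e_{g(1)},\dots,e_{g(5)},1-\omega)
\]
defines a free action of $\Z/4\Z$ on $Z_\theta$. Applying the Lang--Weil estimate \cite{LW54} to the corresponding twist, we find $p^4+O(p^{7/2})$ points of $Z_\theta(\overline\F_p)$ on which Frobenius acts as $\iota$.

At such a point the quintic $\prod(x-e_i)$ lies in $\F_p[x]$, and Frobenius permutes its roots as a $4$-cycle. Moreover $\sigma\omega=1-\omega$, so $2\omega-1$ is a non-zero element of $L_p$. The trace of Frobenius is then zero by Lemma~\ref{lem:quartic}. As $Z_\theta\to U$ is finite, each quintic arises from $O(1)$ points.
\end{proof}

\begin{lemma}\label{lem:lifts}
Let $p$ be odd and let $\bar f\in\F_p[x]$ be a quintic as in Lemma~\ref{lem:count}. Among the monic lifts of $\bar f$ to $\Z_p[x]$, those for which $p$ is anisotropic form an open set of full measure.
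\end{lemma}

\begin{proof}
The quadratic plane $V_p\otimes\Q_p$ and the crystalline cohomology $H$ of the Jacobian depend only on $\bar f$. A lift $f$ determines a Lagrangian plane in $H$ lifting the Hodge filtration. In a suitable basis these planes are the graphs of the symmetric $2\times2$ matrices $\tau$ with entries in $p\Z_p$.

The map from monic separable quintics to the moduli stack of genus two curves is smooth in odd residue characteristic. In genus two the Torelli map is \'etale, since $\mathrm{Sym}^2H^0(\Omega^1)\to H^0((\Omega^1)^{\otimes2})$ is an isomorphism. By Grothendieck--Messing theory, the matrices $\tau\bmod p^n$ classify the deformations of the polarised Jacobian to $\Z/p^n\Z$. So for each $n$, the map $f\bmod p^n\mapsto\tau\bmod p^n$ is surjective with fibres of equal size. Thus $f\mapsto\tau$ is continuous and preserves normalised Haar measure.

There are at most two isotropic lines in $V_p\otimes\Q_p$. Let $\kappa$ span one of them. By the proof of Lemma~\ref{lem:linear}, the condition $\lambda(\kappa)=0$ reads $\langle\kappa u_1,u_2\rangle=0$, which is a polynomial equation in the entries of $\tau$. If it held identically, then $\kappa$ would preserve every Lagrangian plane, hence every line, and so would be a scalar. This is impossible, as $\kappa\neq0$ and $\kappa^2=0$. The solutions therefore form a closed set of measure zero.
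\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:100}]
By Lemmas~\ref{lem:count} and~\ref{lem:lifts}, for each $p$ beyond some bound $p_0$ there is a congruence condition modulo a power of $p$, of density at least $c/2p$, which makes $p$ an anisotropic special prime. By the Chinese remainder theorem, the quintics with no such prime have upper density at most
\[
\prod_{p_0<p\le X}\Big(1-\frac{c}{2p}\Big)
\]
for every $X$. This product tends to $0$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:density}}
Over $\F_p$, the number of monic quintics divisible by the square of an irreducible quadratic is $p(p^2-p)/2$. The number divisible by the fourth power of a linear polynomial is $p^2$. Together these make up a proportion $(p+1)/2p^3$. Over $\F_2$ this accounts for $6$ of the $32$ monic quintics, and another $6$ have an irreducible quartic factor. So a proportion $5/8$ remains at $p=2$.

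For odd $p$ the excluded quintics lie on a fixed closed subscheme of codimension $2$, that of quintics divisible by the square of a quadratic. By Ekedahl's sieve \cite{Eke91} (see also \cite[\S9]{PS99}), the density of $f$ satisfying the conditions of Lemma~\ref{lem:admissible} is the product of the local densities, which is \eqref{eqn:density}. It exceeds $0.54$ because $\sum_{p>2}(p+1)/2p^3<0.127$.

By Hilbert's irreducibility theorem, $100\%$ of monic quintics have Galois group $S_5$, and for these $\End(J_f)_{\overline\Q}=\Z$ by \cite{Zar00}. By Theorem~\ref{thm:100}, $100\%$ have an anisotropic special prime. The result now follows from Theorem~\ref{thm:main}. \qed

\end{document}
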